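\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\MS}{\mathcal S}
\newcommand{\MC}{\mathcal C}
\newcommand{\ML}{\mathcal L}
\newcommand{\ME}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\COR}{\operatorname{COR}}

\title{Sharp size bounds for lifts of second moment polytopes with application to ideal-sparsity and the nonnegative rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
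We show that, for every set $X\subseteq\{0,1\}^n$, any linear description of the moments of degree at most two of the probability measures on $X$ needs $|X|/n^{O(1)}$ inequalities, even with auxiliary variables. Listing the points of $X$ is thus optimal up to a polynomial factor. In particular, the extension complexity of the correlation polytope is $2^n$ up to a polynomial factor, where the previous lower bound was $1.5^n$. More generally, any relaxation that is at least as strong as the first moment relaxation and uses semidefinite blocks of size at most $d$ needs $|X|/n^{O(d)}$ blocks. For graphs of bounded clique number we deduce that one block per maximal clique, as in the ideal-sparse moment relaxation, is optimal up to a polylogarithmic factor among relaxations with bounded blocks. We also obtain $N\times N$ matrices of rank $O(\log^2N)$ and nonnegative rank $N/(\log N)^{O(1)}$. The lower bounds on the nonnegative rank already hold for the parameter $\tau_+$, which is the limit of the dense and ideal-sparse hierarchies.
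\end{abstract}

\section{Introduction}\label{sec:intro}

We consider generalized moment problems with quadratic data over a nonempty set $X\subseteq\{0,1\}^n$. Such a problem sees a probability measure on $X$ only through its moments of degree at most two. It is therefore a linear program over the {\em second moment polytope}
\begin{equation}\label{eqPX}
P(X)=\conv\{[x]_1[x]_1^T: x\in X\}\subseteq \MS^{n+1}_+,\qquad [x]_1=(1,x_1,\ldots,x_n)^T.
\end{equation}
For $X=\{0,1\}^n$ this is, up to an affine isomorphism, the {\em correlation polytope} $\COR_n$, and also the cut polytope of the complete graph on $n+1$ nodes \cite{DS}. For a graph $G=([n],E)$ one may take
\begin{equation}\label{eqXG}
X_G=\{x\in\{0,1\}^n: x_ix_j=0 \text{ for all } i\ne j \text{ with } \{i,j\}\notin E\},
\end{equation}
the set of incidence vectors of the cliques of $G$. This is the Boolean case of the {\em ideal-sparse} setting of Korda, Laurent, Magron and Steenkamp \cite{KLMS}.

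There are two extreme ways of handling $P(X)$. One can describe it exactly with one nonnegative weight per point of $X$, or one can relax it to a single semidefinite constraint of size $n+1$. Sparse relaxations lie in between and use many small semidefinite blocks. The first research direction raised in \cite{KLMS} is to understand the trade-off between the number of blocks and their size. We show that, as long as the blocks are small, no formulation is substantially smaller than the list of all points. The proof rests on a nearly tight lower bound for the nonnegative rank of one explicit matrix.

\subsection*{Organization of the paper}
The remainder of the Introduction reviews earlier work and states the results. Section~\ref{sec:prel} collects three tools about lifts and factorizations. Section~\ref{sec:main} contains the main argument. We apply it to the size of relaxations in Section~\ref{sec:app-lift} and to the gap between rank and nonnegative rank in Section~\ref{sec:app-nn}. Open questions are discussed in Section~\ref{sec:final}.

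\subsection*{Notation}
We write $\MS^m_+$ for the cone of positive semidefinite matrices of size $m$. For matrices, $\langle\cdot,\cdot\rangle$ is the trace inner product, and $\|\cdot\|_1$, $\|\cdot\|_\infty$ are the entrywise norms. The indicator of a condition is $\one[\cdot]$, and $\ee(\theta)=\exp(2\pi\mathrm i\theta)$. We let $\log$ denote the binary logarithm and set $\ln^+=\max\{0,\ln\}$. Throughout $n\ge2$, and $n^{O(1)}$ stands for a positive quantity bounded by $n^C$ for an absolute constant $C$.

For integers $r,d\ge1$, an {\em $(r,d)$-lift} of a convex set $Q$ is a representation
$$Q=\{\pi(z): z\in\R^m,\ F_j(z)\succeq0\ (j\in[r])\},$$
where $\pi$ is affine and each $F_j$ is an affine map into the symmetric matrices of some size at most $d$. Linear equations are free of charge, as they can be eliminated. The {\em extension complexity} $\xc(Q)$ of a polyhedron $Q$ is the least $r$ for which it has an $(r,1)$-lift.

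The {\em nonnegative rank} $\rank_+(M)$ of a nonnegative matrix $M$ is the least number of nonnegative rank-one matrices with sum $M$. It is at least the parameter
$$\tau_+(M)=\inf\big\{\lambda>0: M/\lambda\in\conv\{ab^T: a\ge0,\ b\ge0,\ ab^T\le M\}\big\}$$
of Fawzi and Parrilo \cite{FP16}. The dense and ideal-sparse hierarchies for the nonnegative rank in \cite{KLMS} both converge to $\tau_+(M)$.

\subsection*{Existing lower bounds}
Yannakakis \cite{Yan} related linear lifts to the nonnegative rank. Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{FMPTW} used this to prove $\xc(\COR_n)\ge 2^{\Omega(n)}$. The base of the exponential was improved by Braun and Pokutta \cite{BP}, and then by Kaibel and Weltge \cite{KW}, who obtained $1.5^n$. To our knowledge this is the best earlier bound. All three proofs use the unique disjointness matrix; see \cite{BVG,Ser} for recent work on it. On the basis of numerical experiments, Vandaele, Gillis, Glineur and Tuyttens \cite{VGGT} made a conjecture which implies that the trivial upper bound $2^n$ is the truth.

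For semidefinite lifts of $\COR_n$ with blocks of fixed size $d$, Fawzi and Parrilo \cite{FP13} proved an exponential lower bound whose base tends to $1$ as $d$ grows. Blocks of unrestricted size are treated in \cite{LRS} and in the recent preprint \cite{BI}; our results do not cover that regime.

Finally, Hrube\v s \cite{Hru} asked how far the nonnegative rank of an $N\times N$ matrix can be from its rank. Kwan, Sauermann and Zhao \cite{KSZ} constructed matrices of rank $N^{o(1)}$ and nonnegative rank $N^{1-o(1)}$.

\subsection*{New bounds on the size of lifts}

\begin{theorem}\label{theolift}
There is an absolute constant $C$ with the following property. Let $X\subseteq\{0,1\}^n$ be nonempty and let $Q$ be a convex set with $P(X)\subseteq Q\subseteq\MS^{n+1}_+$. If $Q$ has an $(r,d)$-lift, then
$$r\ge |X|/n^{Cd}.$$
For linear lifts of the polytope itself we have
$$10^{-30}\,n^{-103}\,|X|\le\xc(P(X))\le|X|.$$
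\end{theorem}

No structure is assumed on $X$, and we have made no effort to optimize the constants. In particular,
$$2^n/n^{O(1)}\le \xc(\COR_n)\le 2^n.$$
The inequalities used in the proof have integer coefficients of size $n^{O(1)}$. Objective functions of this size can be optimized over $\{0,1\}^n$ in time $O(1.74^n)$ by an algorithm of Williams \cite{Wil}. Hence no linear lift, and no lift with bounded blocks, can be as small as the running time of this algorithm.

The condition $Q\subseteq\MS^{n+1}_+$ only asks that $Q$ be as strong as the basic semidefinite relaxation. It holds for the dense and for the ideal-sparse moment relaxations. In Section~\ref{sec:app-lift} we deduce that the ideal-sparse relaxation has a nearly optimal number of blocks when the clique number is bounded. We also determine, up to polynomial or polylogarithmic factors, the extension complexity of the quadratic assignment polytope, of marginal polytopes and of the metric cone.

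\subsection*{New bounds on the nonnegative rank}

\begin{theorem}\label{theosquare}
For every sufficiently large $N$ there is a nonnegative integer matrix $M$ of size $N\times N$ with
$$\rank(M)=O(\log^2N)\qquad\text{and}\qquad \rank_+(M)\ge\tau_+(M)\ge N/(\log N)^{O(1)}.$$
\end{theorem}

\subsection*{Roadmap through the proof}
The matrix we study has entries $\ell(x)^2$, where $x\in X$ and $\ell$ ranges over integer affine functions with polynomially bounded coefficients. The key fact concerns an arbitrary set $A\subseteq\{0,1\}^n$. Only a fraction $n^{O(1)}/|A|$ of the functions $\ell$ can nearly avoid the value $0$ on $A$ while often taking the value $1$.

To see this, we first discard a fraction $n^{O(1)}/|A|$ of the functions, so that the values of the remaining ones are smoothly distributed on $A$. Smoothness alone is not enough, since a smooth distribution can have a double zero. So we compare two functions $\ell,\ell'$ with nearby coefficients that both nearly avoid $0$. A three-point interpolation formula, whose relevant terms are nonnegative, forces $\ell'=\ell$ on most of $A\cap\{\ell=1\}$. By Parseval's identity, few functions $\ell'$ can do this.

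The general scheme, with a weight matrix that penalizes zeros, goes back to Razborov \cite{Raz92}; we use it in the form of the hyperplane separation bound (see \cite{Rot}). Smoothness of the distribution of inner products on large product sets was exploited by Razborov \cite{Raz03} and, with Fourier methods, by Rao and Yehudayoff \cite{RY}. The final Parseval step is a form of Lindsey's lemma. The comparison of two nearby functions is the new ingredient.

\section{Preliminaries about lifts and factorizations}\label{sec:prel}

\subsection{From lifts to nonnegative factorizations}

The first lemma is the easy half of the factorization theorem of \cite{Yan,GPT}.

\begin{lemma}\label{lemfact}
Assume $Q$ has an $(r,d)$-lift. Let $y_u$ be finitely many points of $Q$, and let $g_v$ be finitely many affine functions that are nonnegative on $Q$. Then there are positive semidefinite matrices $Y_{j,u},Z_{j,v}$ of size at most $d$ such that
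\begin{equation}\label{eqfact}
g_v(y_u)=\sum_{j=0}^r\langle Y_{j,u},Z_{j,v}\rangle\quad\text{ for all } u,v.
\end{equation}
In particular, if $d=1$, then the matrix $(g_v(y_u))$ has nonnegative rank at most $r+1$.
\end{lemma}

\begin{proof}
Let $z_0$ lie in the relative interior of the feasible set of the lift, and restrict $z$ to the affine hull of this set. The kernel of $F_j(z_0)$ is then contained in the kernel of every $F_j(z)$. After compressing $F_j$ to the range of $F_j(z_0)$, we may thus assume that $z_0$ is strictly feasible. By strong duality there are $Z_{j,v}\succeq0$ and scalars $Z_{0,v}\ge0$ with
$g_v(\pi(z))=Z_{0,v}+\sum_{j=1}^r\langle F_j(z),Z_{j,v}\rangle$ for all $z$. Choose a feasible $z_u$ with $\pi(z_u)=y_u$, and set $Y_{0,u}=1$ and $Y_{j,u}=F_j(z_u)$.
\end{proof}

Small semidefinite blocks can be discretized by a standard net argument. We normalize the blocks so that the total error does not grow with their number.

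\begin{lemma}\label{lemnet}
Let $M$ be a matrix whose entries have the form (\ref{eqfact}), and let $0<\varepsilon\le1$. Then there is a nonnegative matrix $M'$ with
$$\rank_+(M')\le(r+1)(5/\varepsilon)^d\quad\text{ and }\quad\|M'-M\|_1\le\varepsilon\|M\|_1.$$
\end{lemma}

\begin{proof}
All terms in (\ref{eqfact}) are nonnegative, so it suffices to treat a single term $\langle Y_u,Z_v\rangle$. Let $\E_u$ denote the uniform average over $u$. Compress all matrices to the range of $\E_uY_u$ and apply a congruence to the $Y_u$ and its inverse to the $Z_v$. We may then assume $\E_uY_u=I$.

The unit sphere has an $(\varepsilon/2)$-net with at most $(5/\varepsilon)^d$ points. Write $Z_v=\sum_i\lambda_iw_iw_i^T$ with $\lambda_i\ge0$ and unit vectors $w_i$. Obtain $Z_v'$ by replacing each $w_i$ with a nearest point $w_i'$ of the net. The matrix $(\langle Y_u,Z'_v\rangle)$ is a sum of nonnegative matrices of rank at most one, one for each point of the net. By the Cauchy--Schwarz inequality,
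$$\E_u|w_i^TY_uw_i-w_i'^TY_uw_i'|=\E_u|(w_i-w_i')^TY_u(w_i+w_i')|\le\|w_i-w_i'\|\,\|w_i+w_i'\|\le\varepsilon.$$
Therefore $\E_u|\langle Y_u,Z_v-Z_v'\rangle|\le\varepsilon\operatorname{Tr}(Z_v)=\varepsilon\,\E_u\langle Y_u,Z_v\rangle$. Now sum over $v$.
\end{proof}

\subsection{The hyperplane separation bound}

For a real matrix $W$, let $\gamma(W)\ge0$ be the largest sum of the entries of $W$ over a set $A\times B$, where $A$ is a set of rows and $B$ is a set of columns. Part (i) below is well known, and part (ii) is a version that tolerates errors.

\begin{lemma}\label{lemhyp}
Let $M,M'$ be nonnegative matrices and $W$ a matrix with entries at most $1$, all of the same size. Then:
\begin{itemize}
\item[(i)] $\langle W,M\rangle\le\tau_+(M)\,\|M\|_\infty\,\gamma(W)$.
\item[(ii)] For any $\sigma>0$ with $\sigma\ge2\|M\|_\infty$,
$$\langle W,M'\rangle\le\rank_+(M')\,\gamma(W)\,\sigma\big(1+\ln^+(\|M'\|_\infty/\sigma)\big)+2\|M'-M\|_1.$$
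\end{itemize}
\end{lemma}

\begin{proof}
For vectors $a,b\ge0$ we have
\begin{equation}\label{eqlayer}
a_ub_v=\int_0^{\|a\|_\infty}\!\!\int_0^{\|b\|_\infty}\one[a_u>s]\,\one[b_v>s']\,ds'\,ds.
\end{equation}
For fixed $(s,s')$, the integrand is the indicator of a set $A\times B$. Hence $\langle W,ab^T\rangle\le\|ab^T\|_\infty\gamma(W)$, and (i) follows.

For (ii), apply (\ref{eqlayer}) to each term $ab^T$ of an optimal factorization of $M'$, and split the domain according to whether $ss'\le\sigma$. The part where $ss'\le\sigma$ has area at most $\sigma(1+\ln^+(\|M'\|_\infty/\sigma))$, which accounts for the first summand. The other part contributes to an entry $(u,v)$ only if $M'_{uv}>\sigma$. Its total contribution to that entry, over all terms, is then at most $M'_{uv}\le2(M'_{uv}-M_{uv})$. As $W\le1$, this accounts for the second summand.
\end{proof}

\section{Squares of affine functions on the Boolean cube}\label{sec:main}

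Throughout this section we use the parameters
\begin{equation}\label{eqparam}
L=400\,n^{10},\qquad R=nL,\qquad\eta=n^7/L^4,\qquad\text{so that }\ \eta R^3=1/400.
\end{equation}
Set $\MC=\{0,1,\ldots,L-1\}^n$ and $T=\{-1,0,\ldots,n(L-1)-1\}$, and let $\ML$ be the set of affine functions
$$\ell_{c,t}(x)=c^Tx-t\qquad(c\in\MC,\ t\in T).$$
We have $|T|\le R$, and $|\ell(x)|\le R$ for all $\ell\in\ML$ and $x\in\{0,1\}^n$. Moreover, for each $x\in\{0,1\}^n$ and $c\in\MC$, there is exactly one $t\in T$ with $\ell_{c,t}(x)=1$.

\subsection{Few functions skip a value}

For a nonempty set $A\subseteq\{0,1\}^n$, let $f_A(\ell,s)$ be the fraction of the points $x\in A$ with $\ell(x)=s$. Define the set of {\em exceptional} functions
\begin{equation}\label{eqexc}
\ME(A)=\Big\{\ell\in\ML:\ f_A(\ell,0)\le\frac{\eta}{4n^2},\ \ f_A(\ell,1)>100\,\eta\Big\}.
\end{equation}

\begin{proposition}\label{propkey}
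For every nonempty $A\subseteq\{0,1\}^n$ we have
$$|A|\cdot|\ME(A)|\le\Gamma:=5n^4RL^n/\eta^2.$$
\end{proposition}

We fix $A$ and prepare the proof with two lemmas. Set $\theta_0=n/(2L)$ and $\Theta=\{\theta\in\R:\theta_0<|\theta|\le1/2\}$. For $c\in\MC$ and $i,j\in[n]$ define
$$S_0(c,\theta)=\sum_{x\in A}\ee(\theta c^Tx),\qquad S_{ij}(c,\theta)=\sum_{x\in A}x_ix_j\,\ee(\theta c^Tx),$$
$$\Phi(c)=\int_\Theta\Big(|S_0(c,\theta)|+\sum_{i,j=1}^n|S_{ij}(c,\theta)|\Big)\,d\theta.$$
Call $c$ {\em regular} if $\Phi(c)\le\eta|A|$.

\begin{lemma}\label{lemreg}
At most $3(n^2+1)^2L^n/(\eta^2|A|)$ vectors $c\in\MC$ are not regular.
\end{lemma}

\begin{proof}
Let $c$ be uniform in $\MC$ and fix $\theta\in\Theta$. Each coordinate of $c$ satisfies
$$\rho:=|\E\,\ee(\theta c_i)|=\frac{|\sin(\pi L\theta)|}{L|\sin(\pi\theta)|}\le\frac1{2L|\theta|}\le\frac1n.$$
The coordinates are independent. Hence, for any $A'\subseteq A$,
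$$\E\Big|\sum_{x\in A'}\ee(\theta c^Tx)\Big|^2\le\sum_{x\in A'}\ \sum_{y\in\{0,1\}^n}\rho^{\|x-y\|_1}=|A'|(1+\rho)^n\le3|A|.$$
Each of the $n^2+1$ sums $S_0,S_{ij}$ is of this form, and $\Theta$ has measure at most one. Minkowski's inequality gives $\E\,\Phi(c)^2\le3(n^2+1)^2|A|$, and we conclude with Markov's inequality.
\end{proof}

The next lemma counts the zeros of a function $\ell'$ using only three level sets of a nearby function $\ell$.

\begin{lemma}\label{leminterp}
Let $c,c'\in\MC$ be regular, with $c'-c\in\{0,\pm2\}^n$, and let $t\in T$. Set $\ell=\ell_{c,t}$, $\ell'=\ell_{c',t}$, $h(x)=(c'-c)^Tx$, and $A_s=\{x\in A:\ell(x)=s\}$. Then the number
$$\Delta=|\{x\in A:\ell'(x)=0\}|-\sum_{x\in A_{-1}}\frac{h(x)(h(x)+1)}2-\sum_{x\in A_0}\big(1-h(x)^2\big)-\sum_{x\in A_1}\frac{h(x)(h(x)-1)}2$$
satisfies $|\Delta|\le22\,\eta|A|$.
\end{lemma}

\begin{proof}
Let $q_\theta$ be the quadratic polynomial that interpolates $s\mapsto\ee(\theta s)$ at $s=-1,0,1$:
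\begin{align}
q_\theta(s)&=\frac{s(s+1)}2\,\ee(\theta)+(1-s^2)+\frac{s(s-1)}2\,\ee(-\theta)\label{eqq1}\\
&=1+\mathrm i\,s\sin(2\pi\theta)+s^2(\cos(2\pi\theta)-1).\label{eqq2}
\end{align}
For an integer $k$ we have $\one[k=0]=\int_{-1/2}^{1/2}\ee(\theta k)\,d\theta$. Since $\ell'=\ell+h$, relation (\ref{eqq1}) gives
\begin{equation}\label{eqDelta}
\Delta=\int_{-1/2}^{1/2}\ \sum_{x\in A}\ee(\theta\ell(x))\,\big(\ee(\theta h(x))-q_\theta(h(x))\big)\,d\theta.
\end{equation}

First consider the range $|\theta|\le\theta_0$. The interpolation error at $s$ equals $s^3-s$ times a third divided difference. By the Hermite--Genocchi formula, which also holds for complex-valued functions, this divided difference has modulus at most $(2\pi|\theta|)^3/6$. As $h(x)$ is an integer with $|h(x)|\le2n$, we get
$$|\ee(\theta h(x))-q_\theta(h(x))|\le(4\pi n|\theta|)^3/6.$$
This range thus contributes at most
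$$|A|\,\frac{(4\pi n)^3}{6}\cdot\frac{\theta_0^4}{2}=\frac{\pi^3}3\,\eta|A|\le11\,\eta|A|$$
in absolute value to (\ref{eqDelta}).

Now let $\theta\in\Theta$. The sum $\sum_{x\in A}\ee(\theta\ell(x))\ee(\theta h(x))$ has modulus $|S_0(c',\theta)|$. Expanding $h$ and $h^2$ in (\ref{eqq2}), and using $x_i=x_i^2$, we obtain
$$\Big|\sum_{x\in A}\ee(\theta\ell(x))\,q_\theta(h(x))\Big|\le|S_0(c,\theta)|+2\sum_i|S_{ii}(c,\theta)|+8\sum_{i,j}|S_{ij}(c,\theta)|.$$
So $\Theta$ contributes at most $\Phi(c')+10\,\Phi(c)\le11\,\eta|A|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
Fix $t\in T$ and let $B$ be the set of regular $c\in\MC$ with $\ell_{c,t}\in\ME(A)$. Since $4$ divides $L$, we can partition $\MC$ into $L^n/2^n$ cells of the form $u+\{0,2\}^n$. Consider a cell that meets $B$ and fix a point $c\in B$ in it. Let $c'\in B$ be any point of the same cell, and use the notation of Lemma \ref{leminterp}. The set $A_1$ does not depend on $c'$, and $|A_1|>100\,\eta|A|$.

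The values of $h$ are even integers. Hence $h(h+1)/2\ge0$, and $h(h-1)/2\ge\one[h\ne0]$. Both $\ell$ and $\ell'$ are exceptional, and $h^2\le4n^2$. So Lemma \ref{leminterp} gives
\begin{align*}
|\{x\in A_1:h(x)\ne0\}|&\le|\{x\in A:\ell'(x)=0\}|+4n^2|A_0|+22\,\eta|A|\\
&\le24\,\eta|A|\le|A_1|/4.
\end{align*}
Therefore the vector $\xi=(c'-c)/2\bmod2$ satisfies
\begin{equation}\label{eqbias}
\sum_{x\in A_1}(-1)^{\xi^Tx}\ge|A_1|/2.
\end{equation}
Distinct points $c'$ of the cell give distinct vectors $\xi\in\{0,1\}^n$. By Parseval's identity, the squares of the left-hand side of (\ref{eqbias}), taken over all $\xi\in\{0,1\}^n$, add up to $2^n|A_1|$. The cell thus contains at most $4\cdot2^n/|A_1|\le2^n/(25\eta|A|)$ points of $B$. Summing over the cells yields $|B|\le L^n/(25\eta|A|)$.

Together with Lemma \ref{lemreg}, this shows that the number of $c\in\MC$ with $\ell_{c,t}\in\ME(A)$ is at most
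$$\Big(\frac{3(n^2+1)^2}{\eta^2}+\frac1{25\eta}\Big)\frac{L^n}{|A|}\le\frac{5n^4L^n}{\eta^2|A|},$$
where we use $n\ge2$ and $\eta\le1$. There are at most $R$ values of $t$.
\end{proof}

\subsection{Lower bounds on the nonnegative rank}

For a nonempty set $X\subseteq\{0,1\}^n$, define the matrices $M_X$ and $W_X$, indexed by $X\times\ML$, by
\begin{equation}\label{eqMW}
M_X(x,\ell)=\ell(x)^2,\qquad W_X(x,\ell)=\one[\ell(x)=1]-\kappa\,\one[\ell(x)=0]-101\,\eta,
\end{equation}
where $\kappa=8n^2/\eta$. Set $\varepsilon_n=1/(16\kappa R^3)$, and note that $1/\varepsilon_n=n^{O(1)}$.

\begin{theorem}\label{theomat}
For every nonempty $X\subseteq\{0,1\}^n$ the following holds.
\begin{itemize}
\item[(i)] $\tau_+(M_X)\ge2\cdot10^{-30}\,n^{-103}\,|X|$.
\item[(ii)] Every nonnegative matrix $M'$ with $\|M'-M_X\|_1\le\varepsilon_n\|M_X\|_1$ satisfies $\rank_+(M')\ge|X|/n^{O(1)}$.
\end{itemize}
\end{theorem}

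\begin{proof}
Write $M=M_X$ and $W=W_X$. For a nonempty $A\subseteq X$ and $\ell\in\ML$ we have
$$\sum_{x\in A}W(x,\ell)=|A|\,\big(f_A(\ell,1)-\kappa f_A(\ell,0)-101\,\eta\big).$$
This sum is at most $|A|$, and it can be positive only if
\begin{equation}\label{eqmargin}
f_A(\ell,0)<\frac{\eta}{8n^2}\quad\text{ and }\quad f_A(\ell,1)>101\,\eta.
\end{equation}
In that case $\ell\in\ME(A)$. Hence Proposition \ref{propkey} gives $\gamma(W)\le\Gamma$.

Next, $\|M\|_\infty\le R^2$ and $\|M\|_1\le|X|L^nR^3$. Exactly $|X|L^n$ pairs $(x,\ell)$ satisfy $\ell(x)=1$, and $M$ vanishes where $\ell(x)=0$. Using (\ref{eqparam}) we obtain
\begin{equation}\label{eqWM}
\langle W,M\rangle=|X|L^n-101\,\eta\|M\|_1\ge|X|L^n/2.
\end{equation}
Lemma \ref{lemhyp}(i) now gives
$$\tau_+(M)\ge\frac{|X|L^n}{2R^2\Gamma}=\frac{|X|\,\eta^2}{10\,n^4R^3}=\frac{|X|}{10\cdot400^{11}\,n^{103}},$$
which implies (i).

For (ii), note that $\|M'-M\|_1\le|X|L^n/(16\kappa)$ and $\|W\|_\infty\le2\kappa$. With (\ref{eqWM}) this gives
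$$\langle W,M'\rangle-2\|M'-M\|_1\ge|X|L^n/4.$$
Moreover, $\|M'\|_\infty\le2\|M\|_1\le2(2L)^nR^3$. Lemma \ref{lemhyp}(ii) with $\sigma=2R^2$ yields
$$|X|/4\le\rank_+(M')\cdot\frac{\Gamma}{L^n}\cdot2R^2\big(1+\ln((2L)^nR)\big)=\rank_+(M')\cdot n^{O(1)}.\qedhere$$
\end{proof}

\section{Application to the size of moment relaxations}\label{sec:app-lift}

\subsection{Number of blocks versus block size}

\begin{proof}[Proof of Theorem \ref{theolift}]
For $\ell=\ell_{c,t}\in\ML$ set $w=(-t,c)\in\R^{n+1}$. The linear function $Y\mapsto w^TYw$ is nonnegative on $Q$, because $Q\subseteq\MS^{n+1}_+$. Its value at the point $[x]_1[x]_1^T\in Q$ is $\ell(x)^2$. By Lemma \ref{lemfact}, the matrix $M_X$ thus has a factorization of the form (\ref{eqfact}). Lemma \ref{lemnet} and Theorem \ref{theomat}(ii) give
$$(r+1)(5/\varepsilon_n)^d\ge|X|/n^{O(1)},$$
and the first claim follows.

If $d=1$, then $2r\ge r+1\ge\rank_+(M_X)\ge\tau_+(M_X)$, and Theorem \ref{theomat}(i) gives the explicit lower bound. The upper bound holds because $P(X)$ is the image of a simplex with $|X|$ vertices.
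\end{proof}

\begin{example}
Let $X=\{0,1\}^n$ and $1\le d\le n$. Fix the first $n-d+1$ variables in all possible ways, and use one moment matrix of size $d$ for the remaining variables in each case. This gives a set $Q$ as in Theorem \ref{theolift} with a $(2^{n-d+1},d)$-lift. So the least possible number $r$ of blocks satisfies
$$n-Cd\log n\le\log r\le n-d+1.$$
\end{example}

When the points of $X$ have small support, the loss $n^{Cd}$ can be reduced by encoding them with fewer bits.

\begin{lemma}\label{lemenc}
Let $X$ and $Q$ be as in Theorem \ref{theolift}, and let $\phi:\R^n\to\R^m$ be linear, with $m\ge2$. If $Q$ has an $(r,d)$-lift, then $r\ge|\phi(X)\cap\{0,1\}^m|/m^{Cd}$.
\end{lemma}

\begin{proof}
Set $X'=\phi(X)\cap\{0,1\}^m$, which we may assume to be nonempty. Let $D$ be the matrix with $D[x]_1=[\phi(x)]_1$ for all $x$. The set $\{DYD^T:Y\in Q\}$ has an $(r,d)$-lift, contains $P(X')$, and lies in $\MS^{m+1}_+$. Apply Theorem \ref{theolift} to it.
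\end{proof}

\subsection{Optimality of the ideal-sparse relaxation}

Let $G$ be a graph on $[n]$ with maximal cliques $V_1,\ldots,V_p$ and clique number $\omega$. For the set $X_G$ in (\ref{eqXG}), the first ideal-sparse relaxation of \cite{KLMS} consists of the matrices $Y_1+\cdots+Y_p$ with the following properties. Each $Y_k$ is positive semidefinite, is supported on the rows and columns in $\{0\}\cup V_k$, and satisfies $(Y_k)_{ii}=(Y_k)_{0i}$ for $i\in V_k$. In addition, $\sum_k(Y_k)_{00}=1$. This set lies between $P(X_G)$ and $\MS^{n+1}_+$, and it has a $(p,\omega+1)$-lift.

\begin{corollary}\label{corisp}
Let $Q$ be a convex set with $P(X_G)\subseteq Q\subseteq\MS^{n+1}_+$ that has an $(r,d)$-lift. Then
$$r\ge\frac{|X_G|}{n^{Cd}}\qquad\text{ and }\qquad r\ge\frac{\exp(-\omega)\,|X_G|}{(\omega\lceil\log(n+1)\rceil)^{Cd}}.$$
In particular, for fixed $\omega$ and fixed $d\ge\omega+1$, the least possible number of blocks lies between $p/(\log n)^{O(d)}$ and $p$ when $n$ is large.
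\end{corollary}

\begin{proof}
The first bound is Theorem \ref{theolift}. For the second we use color-coding \cite{AYZ}. Color the vertices independently and uniformly with $\omega$ colors. A given clique receives pairwise distinct colors with probability at least $\omega!/\omega^\omega\ge\exp(-\omega)$. Fix a coloring for which at least $\exp(-\omega)|X_G|$ cliques do so.

Give the vertices distinct nonzero labels in $\{0,1\}^b$, where $b=\lceil\log(n+1)\rceil$. Let $\phi:\R^n\to(\R^b)^\omega$ send the $i$-th unit vector to the label of $i$, placed in the block indexed by the color of $i$. Then $\phi$ maps the cliques with pairwise distinct colors to distinct $0/1$ vectors, and Lemma \ref{lemenc} applies. The last claim follows since $|X_G|\ge p$.
\end{proof}

Thus, for bounded clique number, merging cliques into blocks of bounded size can save at most a polylogarithmic factor, and the same holds for any other reformulation with bounded blocks. The first bound is useful for large cliques. The complete graph on $2m$ nodes minus a perfect matching has $3^m$ cliques, so blocks of size $o(m/\log m)$ require $3^{m-o(m)}$ blocks for this graph.

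\subsection{Links to some classical polyhedra}

\begin{corollary}\label{corpoly}
The following bounds hold.
\begin{itemize}
\item[(i)] The quadratic assignment polytope, that is, $P(X)$ for the set $X$ of permutation matrices of size $n$, has extension complexity between $n!/n^{O(1)}$ and $n!$.
\item[(ii)] For $k,q\ge2$, the polytope of all one- and two-variable marginals of $k$ random variables with $q$ states each has extension complexity between $q^k/(k\log q)^{O(1)}$ and $q^k$.
\item[(iii)] For large $n$, the cone of semimetrics on $n$ points has extension complexity between $n^3/(\log n)^{O(1)}$ and $3\binom n3$.
\end{itemize}
\end{corollary}

\begin{proof}
The upper bounds count vertices in (i) and (ii), and triangle inequalities in (iii). The lower bound in (i) is Theorem \ref{theolift} in dimension $n^2$.

The polytope in (ii) is affinely isomorphic to $P(X)$, where $X\subseteq(\{0,1\}^q)^k$ consists of the $k$-tuples of unit vectors. Apply Lemma \ref{lemenc} to the linear map that writes each state with $\lceil\log q\rceil$ bits.

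For (iii), let $m$ be the largest integer with $3\cdot2^m\le n$. Choose three disjoint sets of points $U_1,U_2,U_3$ and identify each of them with $\{0,1\}^m$. For an affine function $\ell$ on $\R^{3m}$ we can write
$$\ell(u,v,w)^2=\varphi_{12}(u,v)+\varphi_{23}(v,w)+\varphi_{13}(u,w)\qquad(u\in U_1,\ v\in U_2,\ w\in U_3).$$
For a large number $\Lambda$, define the distances
$$\delta(u,v)=2\Lambda+\varphi_{12}(u,v),\quad\delta(v,w)=2\Lambda+\varphi_{23}(v,w),\quad\delta(u,w)=4\Lambda-\varphi_{13}(u,w),$$
and let all other pairs of distinct points have distance $3\Lambda$. The triangle inequality $\delta(u,v)+\delta(v,w)\ge\delta(u,w)$ has slack $\ell(u,v,w)^2\ge0$. Every other triangle inequality has slack at least $\Lambda-O(1)$ as $\Lambda\to\infty$. Hence $\delta$ is a metric. So the transpose of $M_X$, for $X=\{0,1\}^{3m}$, is a matrix of slacks of triangle inequalities at points of the cone. Now apply Lemma \ref{lemfact} and Theorem \ref{theomat}(i).
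\end{proof}

A near-cubic lower bound for a different polyhedron, the spanning tree polytope, was recently obtained in \cite{ST}.

\section{Application to the nonnegative rank}\label{sec:app-nn}

The entries of $M_X$ are quadratic polynomials in $x$, so its rank is at most $1+n+\binom n2$. However, $M_X$ has many more columns than rows. We show that a random selection of $|X|$ columns retains the lower bound.

\begin{proof}[Proof of Theorem \ref{theosquare}]
Set $n=\lceil\log N\rceil$ and choose $X\subseteq\{0,1\}^n$ with $|X|=N$. Draw $\ell_1,\ldots,\ell_N$ independently and uniformly from $\ML$. Let $M$ and $W$ be the $N\times N$ matrices formed by the corresponding columns of $M_X$ and $W_X$. Then $\rank(M)=O(\log^2N)$ and $\|M\|_\infty\le R^2$.

\smallskip
We first bound $\langle W,M\rangle$ from below. It is a sum of $N$ independent terms, one for each column. Each term has absolute value at most $N$, since $101\,\eta R^2\le1$. By (\ref{eqWM}) and $|\ML|\le RL^n$, each term has mean at least $N/(2R)$. Chebyshev's inequality shows that
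\begin{equation}\label{eqs1}
\langle W,M\rangle\ge N^2/(4R)
\end{equation}
holds with probability at least $1-16R^2/N$, which exceeds $1/2$ for large $N$.

\smallskip
To bound $\gamma(W)$, we group the nonempty sets $A\subseteq X$ into few classes. Set $\beta=\eta/(16n^2)$ and $m=\lceil\beta^{-2}\ln(4|\ML|)\rceil=n^{O(1)}$. By Hoeffding's inequality and a union bound, each $A$ has a sequence of $m$ of its points in which the frequency of the event $\ell(x)=s$ is within $\beta$ of $f_A(\ell,s)$, for all $\ell\in\ML$ and $s\in\{0,1\}$. Fix one such sequence for each $A$, and put two sets in the same class when their sequences coincide. There are at most $2^{nm}$ classes. In each class fix a set of maximum cardinality, and let $A^*$ denote the one chosen in the class of $A$.

For $s\in\{0,1\}$, the numbers $f_A(\ell,s)$ and $f_{A^*}(\ell,s)$ differ by at most $2\beta=\eta/(8n^2)$. Comparing (\ref{eqmargin}) with (\ref{eqexc}), we see that $\sum_{x\in A}W_X(x,\ell)>0$ implies $\ell\in\ME(A^*)$. Let $\nu(A^*)$ be the number of $k\in[N]$ with $\ell_k\in\ME(A^*)$. Since $|A|\le|A^*|$, we obtain
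$$\gamma(W)\le\max_{A^*}\ |A^*|\,\nu(A^*).$$

The variable $\nu(A^*)$ is binomial. By Proposition \ref{propkey}, its mean $\mu(A^*)$ is at most $N\Gamma/(|\ML|\,|A^*|)\le n^{O(1)}N/|A^*|$. As $\E\,2^{\nu(A^*)}\le4^{\mu(A^*)}$, the inequality
$$\nu(A^*)\le2\mu(A^*)+nm+2$$
fails with probability at most $2^{-nm-2}$. So it holds for all classes at once with probability at least $3/4$. In that case, using $|A^*|\le N$,
\begin{equation}\label{eqs2}
\gamma(W)\le n^{O(1)}N.
\end{equation}
Some outcome satisfies both (\ref{eqs1}) and (\ref{eqs2}). For this outcome, Lemma \ref{lemhyp}(i) gives $\tau_+(M)\ge N/n^{O(1)}$.
\end{proof}

On these matrices the hierarchies of \cite{KLMS} therefore converge to a value within a polylogarithmic factor of the nonnegative rank. Note also that $\ell(x)^2=\langle[x]_1[x]_1^T,ww^T\rangle$ with $w=(-t,c)$, so their positive semidefinite rank is only $O(\log N)$.

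\section{Concluding remarks}\label{sec:final}

We have determined the extension complexity of every second moment polytope of a $0/1$ set up to a polynomial factor. Three questions remain open.

\paragraph*{The exact value.}
Our constants are large, and the bound improves on $1.5^n$ only when $n$ is in the thousands. We do not know whether $\xc(\COR_n)=2^n$ holds exactly. We also do not settle the conjecture of \cite{VGGT}, which concerns the specific matrix with entries $(1-a^Tb)^2$ for $a,b\in\{0,1\}^n$.

\paragraph*{Large blocks.}
Theorem \ref{theolift} gives no information once $d$ exceeds a constant multiple of $n/\log n$. Some restriction is necessary, since $Q=\MS^{n+1}_+$ is allowed. It is natural to ask whether $n^{Cd}$ can be replaced by $2^{O(d)}n^{O(1)}$. For exact lifts of $\COR_n$ with large blocks one would need inequalities that are not sums of squares of affine functions.

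\paragraph*{Finite levels of the hierarchies.}
Our weight matrix charges every entry, so the proof uses the values of $M_X$ and not only its support. We do not know whether the fractional biclique cover number of $M_X$, or a fixed level of the ideal-sparse hierarchy, is already as large as $|X|/n^{O(1)}$.

\end{document}
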